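\documentclass{elsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\BB{\mathbb{B}}
\newcommand\KK{\mathbb{K}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\hD{\widehat{D}}
\newcommand\eps{\varepsilon}
\newcommand\dbar{\bar\partial}
\DeclareMathOperator\ind{ind}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\id{id}
\DeclareMathOperator\GL{GL}

\begin{document}

\begin{frontmatter}
\title{An Index Theorem for Toeplitz Operators on Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the C$^*$-algebra generated by the Toeplitz operators on the Bergman space of a bounded domain which is convex, or biholomorphic to a convex domain. Neither symmetry nor boundary regularity is assumed. We embed this algebra in the C$^*$-algebra of a groupoid of affine rescalings, whose unit space is a compactification of the domain. We prove that Berezin--Toeplitz quantisation identifies the topological $K$-theory of every invariant stratum with the $K$-theory of the corresponding subquotient of the groupoid algebra. This expresses all index maps topologically and extends Boutet de Monvel's formula to every Fredholm element of the Toeplitz algebra. For semialgebraic convex domains, and for homogeneous domains in a rational realisation, the Toeplitz algebra is of type~I, and we describe a finite composition series of the groupoid algebra. This carries Upmeier's theory beyond symmetric domains. Some tameness is necessary: we construct a smoothly bounded convex domain in $\CC^3$ whose Toeplitz algebra is not of type~I.
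\end{abstract}
\end{frontmatter}

\section{Introduction}

Let $D$ be a bounded domain in $\CC^n$, and let $P$ be the orthogonal projection of $L^2(D)$ onto the Bergman space $A^2(D)$ of holomorphic functions. The Toeplitz algebra $\cT(D)$ is the C$^*$-algebra generated by the operators
\[
T_fh=P(fh)\quad\text{for all } f\in C(\overline D),\ h\in A^2(D)\ .
\]
If $D$ is the ball, or more generally strongly pseudoconvex, these operators commute modulo the ideal $\KK$ of compact operators, and there is an extension
\[
0\longrightarrow\KK\longrightarrow\cT(D)\longrightarrow C(\partial D)\longrightarrow0\ .
\]
An operator $T_u$ with smooth matrix symbol is then Fredholm exactly when $u$ is invertible on $S=\partial D$. By the theorems of Venugopalkrishna \cite{Ve} and Boutet de Monvel \cite{BdM}, its index is
\begin{equation}\label{eq:bdm}
w_S(u)=-\frac{(n-1)!}{(2n-1)!\,(2\pi i)^n}\int_S\tr\,(u^{-1}du)^{2n-1}\ .
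\end{equation}

For a convex domain, this picture breaks down as soon as the boundary contains an analytic disc, cf.~\cite{FS}. The symbols are then themselves operators. One has to ask whether $\cT(D)$ is of type~I, find a composition series, and compute the index maps between its subquotients.

For bounded symmetric domains, Upmeier answered these questions by Jordan algebraic methods \cite{U1,U2,U3}. Reinhardt domains were treated by Curto and Muhly \cite{CM} and by Salinas, Sheu and Upmeier \cite{SSU}, who found non-convex examples which are not of type~I. The parallel theory of Wiener--Hopf operators on a cone concerns the Hardy space of a tube domain. There, the step beyond the symmetric case was taken by Alldridge and Johansen \cite{AJ1,AJ2}, see also \cite{Al}. Using the groupoid of Muhly and Renault \cite{MR}, which is built from the limits of translates of the cone, they obtained a composition series and a topological formula for the index maps, under compactness and smoothness conditions on the faces. To our knowledge, there is no corresponding theory for Toeplitz operators on general convex domains, or even on homogeneous ones.

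We obtain one by replacing translations with affine maps. Fix a biholomorphism $\beta_0:\Omega_0\to D$, where $\Omega_0$ is convex; the basic case is $\Omega_0=D$, $\beta_0=\id$. Let $G$ be the group of affine maps of $\CC^n$ whose linear part is lower triangular with positive diagonal. For $z\in\Omega_0$, there is a unique $g\in G$ such that $g(0)=z$ and the Bergman metric of $g^{-1}\Omega_0$ is Euclidean at the origin. The pairs $(g^{-1}\Omega_0,\beta_0\circ g)$ obtained in this way form a copy of $D$, and their closure is a compactification $\hD$ of $D$. A point $x$ of $\partial\hD=\hD\setminus D$ is a convex domain $\Omega_x$ with a holomorphic map $\beta_x:\Omega_x\to\partial D$. Restricting the action groupoid of $G$ to $\hD$, we obtain the \emph{rescaling groupoid} $\cG$.

Identify $L^2(D)$ with $L^2(\Omega_0)$, and let $K$ be the Bergman kernel of $\Omega_0$ on the diagonal. For $s\geqslant0$, let $P^s$ project onto the functions $fK^{-s/2}$ with $f$ holomorphic, so that $P^0=P$. Write $T^s_u$ for the compression of $u$ to the range of $P^s$, which is a weighted Bergman space. We extend operators on these ranges by the identity. Two of them are called \emph{stably homotopic} if, after adding identity blocks, they are joined by a path of Fredholm matrices over the unitisation of $C^*(\cG)$. Topological $K$-theory is taken with compact supports.

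\begin{thm}\label{thm:index}
Let $D$ be a bounded domain which is biholomorphic to a convex domain.
\begin{enumerate}
\item[(i).] The algebra $\cA=C^*(\cG)$ acts faithfully on $L^2(D)$ and contains $\KK$, $\cT(D)$ and all $P^s$. For every locally closed invariant $Y\subset\hD$, the maps $\phi\mapsto P^s\phi P^s$ induce, as $s\to\infty$, an isomorphism
\[
q_Y:K^*(Y)\longrightarrow K_*(C^*(\cG|Y))\ .
\]
If $F\subset Y$ is closed and invariant, the index map of the extension
\[
0\longrightarrow C^*(\cG|Y\setminus F)\longrightarrow C^*(\cG|Y)\longrightarrow C^*(\cG|F)\longrightarrow0
\]
is $q_{Y\setminus F}\circ\delta\circ q_F^{-1}$, where $\delta$ is the topological coboundary map.
\item[(ii).] Let $a$ be a Fredholm matrix over $\cT(D)$. There is a unique class $[u]\in K^1(\partial\hD)$ such that $a$ is stably homotopic to $T_u^s$ for large $s$. Here, $u$ is extended continuously to $\hD$ and smoothly to $D$. If $S$ bounds a smooth domain $D'\Subset D$ outside of which $u$ is invertible, then
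\[
\ind a=w_S(u)\ .
\]
\end{enumerate}
\end{thm}

Thus, the operator valued symbol of $a$ can always be deformed to a matrix valued one, in an essentially unique way. The next theorem provides the composition series.

\begin{thm}\label{thm:type}
Assume that the graph of $\beta_0$ is semialgebraic or, more generally, definable in an o-minimal expansion of the real field. Then $\cT(D)$ and $\cA$ are of type~I.

More precisely, let $Y_j$ be the set of $x\in\hD$ whose isotropy group $G_x$ has dimension $j$. Then $Y_0=D$, and there are ideals
\[
0=I_0\subset I_1=\KK\subset\dots\subset I_{2n+1}=\cA\quad\text{with}\quad I_{j+1}/I_j=C^*(\cG|Y_j)\ .
\]
The groups $G_x$ are connected, simply connected and completely solvable. As a set, the spectrum of $I_{j+1}/I_j$ is the disjoint union of the unitary duals $\widehat{G_x}$, one for each orbit in $Y_j$. Every irreducible representation of $\cT(D)$ is contained in the restriction of one of these representations. The index maps of the series are the coboundary maps of the stratification $(Y_j)$ of $\hD$.
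\end{thm}

This applies to all bounded semialgebraic convex domains. It also applies to homogeneous domains. Each of these is biholomorphic to a homogeneous Siegel domain \cite{VGP}, which is convex and semialgebraic, and for $\beta_0$ one may take any rational bounded realisation, such as the Cayley transforms of \cite{No}.

Convexity cannot be weakened to pseudoconvexity in Theorem~\ref{thm:type}, since some of the examples of \cite{SSU} are definable using the real exponential function. Nor can definability be replaced by smoothness.

\begin{thm}\label{thm:wild}
There is a bounded convex domain $D\subset\CC^3$ with $C^\infty$ boundary such that a subalgebra of $\cT(D)$ has an irrational rotation algebra as a quotient. In particular, $\cT(D)$ is not of type~I.
\end{thm}

Two special cases illustrate these results. If $\partial D$ contains no analytic disc, then all the maps $\beta_x$, $x\in\partial\hD$, are constant. For $a=T_f$, the class $[u]$ is then the pullback of $[f]$, and we recover \eqref{eq:bdm}. For the polydisc, $\hD=\overline D$. The stratum $Y_{2k}$ consists of the points with exactly $k$ coordinates of modulus one, and its isotropy groups are products of $k$ copies of the $ax+b$ group. The symbol $u$ lives on the whole sphere $\partial D$, and the index is a complete invariant of stable homotopy.

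We point out two limitations. The algebra $\cA$ is larger than $\cT(D)$, and we do not compute the $K$-groups of $\cT(D)$ or decide which representations remain inequivalent on it. Moreover, $[u]$ is obtained from $a$ by a finite sequence of connecting maps (Remark~\ref{rem:inverse}), not by a pointwise formula.

The proof has three main ingredients. First, a uniform $\dbar$ estimate and the amenability of $G$ place the projections $P^s$ in $\cA$. Secondly, a chain of one-variable Wiener--Hopf extensions reduces the bijectivity of $q$ to the case of a free action, where it follows from \eqref{eq:bdm} for the ball. Thirdly, in the definable case every limit of rescalings is a limit along a path, and such a limit has a larger isotropy group.

Several ideas are borrowed. The compactness of affine rescalings is due to Frankel \cite{Fr}, and the estimates for the Bergman metric are known \cite{NP,Zi}. Limits of Toeplitz operators have been used on the ball in \cite{Ha}, among others. Cutting off kernels by positive definite functions is standard in coarse geometry, cf.~\cite{SZ}. Quantisation was related to $K$-homology by Guentner \cite{Gu}, and Wiener--Hopf extensions to the Thom isomorphism by Rieffel \cite{Ri}. Theorem~\ref{thm:index}~(i) is in the spirit of the Baum--Connes theorem for amenable groupoids \cite{Tu}, which we do not use. Lemma~\ref{lem:path} adapts an argument of Peterzil and Steinhorn \cite{PS}.

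Sections 2 to 5 develop the tools, and Section 6 applies them. In Section 2, we construct the groupoid. Section 3 defines the quantisation map, and Section 4 shows that it is an isomorphism. Section 5 studies the orbits in the definable case. The three theorems are proved in Section 6.

\section{The Rescaling Groupoid}

\subsection{Preliminaries}

We write $\BB$ for the open unit ball, and $C$ for constants which depend only on $n$. Groupoids are second countable, locally compact and Hausdorff; see \cite{Re} for their C$^*$-algebras. An open invariant subset of the unit space gives a short exact sequence of full C$^*$-algebras.

Let $N$ be a closed set of units of a groupoid $\mathcal H$ which meets every orbit. If the range map $r^{-1}(N)\to N$ and the source map $r^{-1}(N)\to\mathcal H^{(0)}$ are open, then $\mathcal H|N$ is equivalent to $\mathcal H$. Given Haar systems, their C$^*$-algebras are then Morita equivalent \cite{MRW}. Amenability is preserved by equivalence, and implies that the full and reduced algebras agree \cite{ADR}.

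We need two further results. The first is Connes's Thom isomorphism \cite{Co}: if a connected, simply connected solvable Lie group $G$ acts on a C$^*$-algebra $B$, then $K_i(B\rtimes G)\cong K_{i+\dim G}(B)$.

The second is an $L^2$ estimate. Let $\psi$ be smooth and strictly plurisubharmonic on a pseudoconvex domain in $\CC^n$. Measure forms in the metric $i\partial\dbar\psi$, and assume that $|\partial\psi|\leqslant M$. For $s\geqslant0$ and a $\dbar$-closed $(0,1)$-form $\alpha$, there is a solution of $\dbar f=\alpha$ with
\begin{equation}\label{eq:hdf}
\int|f|^2e^{-s\psi}\leqslant\frac{C_M}{1+s}\int|\alpha|^2e^{-s\psi}\ ,
\end{equation}
whenever the right hand side is finite. For $s\geqslant1$, this is H\"ormander's theorem \cite{Ho}. For $s\leqslant1$, it is the estimate of Donnelly and Fefferman \cite{DF}, in the form given in \cite{Bl}.

\subsection{Convex Domains and their Bergman Kernels}

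A convex domain $\Omega\subset\CC^n$ is called \emph{proper} if it contains no complex affine line. For $z\in\Omega$, set
\[
\|v\|_{\Omega,z}=\inf\{1/r\mid z+\lambda v\in\Omega\text{ whenever }|\lambda|<r\}\ .
\]
This is the maximum over $|\lambda|=1$ of the Minkowski functional of $\Omega-z$ at $\lambda v$. It is a seminorm, and a norm exactly if $\Omega$ is proper.

We write $\Omega_k\to\Omega$ if the closures converge in the Fell topology. In that case, compact subsets of $\Omega$ eventually lie in $\Omega_k$, compact sets disjoint from $\overline\Omega$ eventually miss $\Omega_k$, and the Minkowski functionals converge locally uniformly. In particular, $\|v\|_{\Omega,z}$ is jointly continuous.

For proper $\Omega$, let $K_\Omega$ be the Bergman kernel and $\psi_\Omega(z)=\log K_\Omega(z,z)$. Let $b_\Omega(z;v)$ be the length of $v$ in the Bergman metric $i\partial\dbar\psi_\Omega$.

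\begin{lem}\label{lem:metric}
The Bergman metric of a proper convex domain is complete, and
\[
C^{-1}\|v\|_{\Omega,z}\leqslant b_\Omega(z;v)\leqslant C\|v\|_{\Omega,z}\ ,\qquad|\partial\psi_\Omega(z)v|\leqslant C\,b_\Omega(z;v)\ .
\]
\end{lem}

\begin{pf}
The assertions are affinely invariant. By John's theorem, we may assume that $z=0$ and $c^{-1}|v|\leqslant\|v\|_{\Omega,0}\leqslant|v|$, where $c=\sqrt{2n}$. Then $\BB\subset\Omega$. For a unit vector $v$, there is $\lambda$ with $|\lambda|\leqslant c$ and $\lambda v\notin\Omega$. Separation gives a linear form $\ell$ with $\re\ell<1$ on $\Omega$, $\|\ell\|\leqslant1$ and $|\ell(v)|\geqslant1/c$. Choose $\ell_1,\dots,\ell_n$ in this way, each time taking $v$ in the kernel of the previous forms. Then $|\det(\ell_1,\dots,\ell_n)|\geqslant c^{-n}$, and
\[
\BB\subset\Omega\subset\{\re\ell_j<1\text{ for all }j\}\ .
\]
The last domain is the image of a fixed product of half-planes under a linear map from a fixed compact subset of $\GL(n,\CC)$.

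We have $K_\Omega(0,0)=\sup|f(0)|^2$ and $K_\Omega(0,0)\,b_\Omega(0;v)^2=\sup|f'(0)v|^2$, where $f$ runs through the unit ball of $A^2(\Omega)$, subject to $f(0)=0$ in the second case. Both suprema decrease as $\Omega$ grows. Hence, for $|v|=1$, both are bounded above and below. The Cauchy estimate on $\BB$ for $K_\Omega(\cdot,0)$ bounds $\partial\psi_\Omega(0)$.

If $\re\ell<t$ on $\Omega$, then $\|v\|_{\Omega,z}\geqslant|\ell(v)|/(t-\re\ell(z))$. So $\ell$ is Lipschitz into the half-plane with its Poincar\'e metric. Using $\ell_1,\dots,\ell_n$, we see that a path of finite length is bounded. Using a supporting functional, we see that it cannot accumulate at a boundary point.
\end{pf}

For $s\geqslant0$, let $H^s_\Omega\subset L^2(\Omega)\subset L^2(\CC^n)$ consist of the square integrable functions $fe^{-s\psi_\Omega/2}$ with $f$ holomorphic. Let $P^s_\Omega$ be the projection onto this space and $K^s_\Omega$ its integral kernel. By \eqref{eq:hdf} and Lemma~\ref{lem:metric}, if $f$ is locally Lipschitz and $h=fe^{-s\psi_\Omega/2}\in L^2(\Omega)$, then
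\begin{equation}\label{eq:dist}
\|(1-P^s_\Omega)h\|^2\leqslant\frac C{1+s}\int_\Omega|\dbar f|^2e^{-s\psi_\Omega}\ ,
\end{equation}
the form $\dbar f$ being measured in the Bergman metric.

\begin{prop}\label{prop:cont}
The kernel $K^s_\Omega(z,w)$ is jointly continuous in $(\Omega,s,z,w)$. So are all derivatives of $K_\Omega(z,w)$ in $z$ and $w$.
\end{prop}

\begin{pf}
Let $(\Omega_k,s_k)\to(\Omega,s)$, and abbreviate the associated objects by $H_k,P_k,\psi_k$ and $H,P,\psi$. Assume for the moment that $s_k\psi_k\to s\psi$ locally uniformly on $\Omega$. We claim that $P_k\to P$ strongly.

A weak limit of vectors in $H_k$ vanishes outside $\overline\Omega$, and on $\Omega$ it is $e^{-s\psi/2}$ times a holomorphic function. Since $\partial\Omega$ is a null set, it lies in $H$. Hence, $\|P_kh\|^2=(P_kh|h)\to0$ for $h\perp H$.

Now let $h=fe^{-s\psi/2}\in H$ and $\eps>0$. By completeness, there is a Lipschitz function $\chi$ with compact support in $\Omega$ such that $\|(1-\chi)h\|\leqslant\eps$ and $|d\chi|\leqslant\eps$ in the metric $b_\Omega$. By Lemma~\ref{lem:metric}, $b_{\Omega_k}\geqslant C^{-1}b_\Omega$ on the support of $\chi$ for large $k$. Apply \eqref{eq:dist} on $\Omega_k$ to $\chi fe^{-s_k\psi_k/2}$, which converges to $\chi h$. We get $\limsup\|(1-P_k)h\|\leqslant\eps+C\eps\|h\|$, and the claim follows.

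Let $\theta$ be a radial bump function of integral one and small support, and put $\kappa_z=e^{s(\psi-\psi(z))/2}\theta(\cdot-z)$. By the mean value property, $K^s_\Omega(z,w)=(P\kappa_w|\kappa_z)$. So the kernels converge locally uniformly.

The assumption holds trivially if all $s_k=0$. This case shows that $\psi_k\to\psi$ locally uniformly, so the assumption always holds. The statement on derivatives follows from the Cauchy estimates.
\end{pf}

\subsection{Construction of the Groupoid}\label{sec:groupoid}

Fix $R\geqslant1$ with $D\subset R\BB$. Let $\cX$ be the set of pairs $x=(\Omega_x,\beta_x)$, where $\Omega_x$ is a proper convex domain and $\beta_x:\Omega_x\to R\overline\BB$ is holomorphic. Put $\varrho_x=\min(1,\dist(\cdot,\CC^n\setminus\Omega_x))$. The function $F_x=(\varrho_x,\varrho_x\beta_x)$, extended by zero, is continuous on $\CC^n$ and determines $x$. We give $\cX$ the metric
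\[
d(x,y)=\sup\nolimits_z\,(1+|z|)^{-1}|F_x(z)-F_y(z)|\ .
\]
Then $x_k\to x$ means that $\Omega_{x_k}\to\Omega_x$ and $\beta_{x_k}\to\beta_x$ locally uniformly on $\Omega_x$. By the selection theorems of Blaschke and Montel, the sets
\begin{equation}\label{eq:compact}
\{x\mid z\in\Omega_x\ ,\ c^{-1}|v|\leqslant\|v\|_{\Omega_x,z}\leqslant c|v|\text{ for all }v\}
\end{equation}
are compact. Hence, $\cX$ is locally compact and second countable.

Write $L_g$ for the linear part of $g\in G$, and $T\subset G$ for the subgroup fixing $0$. The group $G$ is isomorphic to a connected group of real triangular matrices with positive diagonal. It is therefore simply connected, completely solvable and amenable, and its exponential map is bijective. It acts continuously on $\cX$ from the right by
\[
xg=(g^{-1}\Omega_x,\beta_x\circ g)\ .
\]

Call $x$ \emph{normal} if $0\in\Omega_x$ and $b_{\Omega_x}(0;v)=|v|$ for all $v$. By Lemma~\ref{lem:metric} and Proposition~\ref{prop:cont}, the normal points form a closed subset of a set \eqref{eq:compact}, and hence a compact set. By the Cholesky factorisation, for $z\in\Omega_x$ there is a unique $g_{x,z}\in G$ such that $g_{x,z}(0)=z$ and $xg_{x,z}$ is normal. Denote its linear part by $L_{x,z}$. The element $g_{x,z}$ is smooth in $z$, and it is continuous in $(x,z)$ together with its derivatives. Uniqueness gives
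\begin{equation}\label{eq:equiv}
h\,g_{xh,z}=g_{x,h(z)}\quad\text{for all }h\in G\ .
\end{equation}
Fix a norm on the Lie algebra $\mathfrak g$. Then
\begin{equation}\label{eq:lip}
|g_{x,z}^{-1}\,d_zg_{x,z}(v)|\leqslant C\,b_{\Omega_x}(z;v)\ .
\end{equation}
Indeed, by \eqref{eq:equiv} it suffices to check this for $x$ normal and $z=0$, where it follows from compactness.

\begin{defn}
A \emph{family} is a second countable, locally compact Hausdorff right $G$-space $Z$ with a continuous equivariant map to $\cX$. For $y\in Z$, we write $\Omega_y$, $g_{y,z}$, etc.\ for the objects attached to its image. Let $N(Z)$ be the closed set of points with normal image, and put $\cG(Z)=(Z\rtimes G)|N(Z)$.
\end{defn}

The arrows of $\cG(Z)$ are the pairs $(y,g_{y,z})$ with $y\in N(Z)$ and $z\in\Omega_y$. By \eqref{eq:equiv}, the measures $(\det L_{y,z})^{-2}dz$ on $\Omega_y$ form a Haar system. Let $A(Z)=C^*(\cG(Z))$.

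\begin{prop}\label{prop:morita}
The groupoid $\cG(Z)$ is amenable, and $A(Z)$ is Morita equivalent to $C_0(Z)\rtimes G$.
\end{prop}

\begin{pf}
The action map is a homeomorphism of $N(Z)\times T$ onto the open set $\{y\mid0\in\Omega_y\}$, with inverse $y\mapsto(yg_{y,0},g_{y,0}^{-1})$. Composing with translations, we see that the action map $N(Z)\times G\to Z$ is open and surjective. So $\cG(Z)$ is equivalent to the amenable groupoid $Z\rtimes G$.
\end{pf}

The proof also shows that $Y\mapsto YG$ matches the open, closed and locally closed invariant subsets of $N(Z)$ with those of $Z$.

For $y\in Z$, the regular representation $\lambda_y$ of $A(Z)$ acts on $L^2(\Omega_y)$. It sends $k\in C_c(\cG(Z))$ to the operator with integral kernel
\begin{equation}\label{eq:regular}
\frac{k(yg_{y,z},\,g_{y,z}^{-1}g_{y,w})}{\det L_{y,z}\,\det L_{y,w}}\ .
\end{equation}
A function $\phi\in C_0(N(Z))$ is a multiplier of $A(Z)$, and acts by multiplication with $\phi(yg_{y,z})$. The norm $\|\lambda_y(a)\|$ is $G$-invariant and lower semicontinuous in $y$, and its supremum is $\|a\|$. We therefore regard elements of $A(Z)$ as fields of operators on the spaces $L^2(\Omega_y)$.

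The domain $\Omega_0$ is proper by Liouville's theorem. Let $X\subset\cX$ be the orbit closure of $x_0=(\Omega_0,\beta_0)$, and define
\[
\hD=N(X)\ ,\quad\cG=\cG(X)\ ,\quad\cA=A(X)\ ,\quad\pi:\hD\to\overline D:x\mapsto\beta_x(0)\ .
\]

\begin{prop}\label{prop:hat}
The space $\hD$ is compact, and $\pi$ maps the dense open subset $\pi^{-1}(D)=N(x_0G)$ homeomorphically onto $D$. The representation $\lambda_{x_0}$ is faithful and maps $A(x_0G)$ onto $\KK$. For $x\in X\setminus x_0G$, we have $\beta_x(\Omega_x)\subset\partial D$.
\end{prop}

\begin{pf}
Define $\iota:D\to\hD$ by $\iota(\beta_0(z))=x_0g_{x_0,z}$. This is a continuous section of $\pi$ with image $N(x_0G)$. If $y_k\in x_0G$ converge to $x\in\hD$, then so do the normal points $y_kg_{y_k,0}$. So $\iota(D)$ is dense. If $\iota(w_k)\to x$ and $\pi(x)\in D$, then $w_k\to\pi(x)$, whence $x=\iota(\pi(x))$. This proves the first assertion.

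Since $\beta_0$ is injective, $x_0$ has trivial stabiliser, and $\cG(x_0G)$ is the pair groupoid of $D$. The orbit of $x_0$ is dense, so $\lambda_{x_0}$ is faithful by semicontinuity. The last assertion holds because $\beta_x(z)=\pi(xg_{x,z})$.
\end{pf}

\section{The Quantisation Map}

\subsection{Bergman Projections in the Groupoid Algebra}

\begin{lem}\label{lem:comm}
Let $\mathcal H$ be a separable Hilbert space, and let $\xi:\Omega\to\mathcal H$ be a bounded $C^1$ map with $\|d\xi_z(v)\|\leqslant\eps\,b_\Omega(z;v)$. Consider $\xi$ as a multiplication operator $L^2(\Omega)\to L^2(\Omega)\otimes\mathcal H$. Then
\[
\|(P^s_\Omega\otimes1)\xi-\xi P^s_\Omega\|\leqslant C\eps(1+s)^{-1/2}\ .
\]
\end{lem}

\begin{pf}
Write $P=P^s_\Omega$ and $Q=P\otimes1$. The operator is $Q\xi(1-P)-(1-Q)\xi P$. For holomorphic $f$, we have $|\dbar(\xi f)|\leqslant C\eps|f|$. Applying \eqref{eq:dist} to each coordinate and summing, we bound the second term. The adjoint of the first term is $(1-P)\xi^*Q$. For holomorphic $\mathcal H$-valued $f$, we have $|\dbar(f|\xi)|\leqslant C\eps\|f\|$, and \eqref{eq:dist} applies again.
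\end{pf}

Let $P^s$ denote the field of projections $(P^s_{\Omega_y})_{y\in Z}$.

\begin{prop}\label{prop:member}
Let $Z$ be a family and $\phi\in C_0(N(Z))$. Then $\phi P^s$ belongs to $A(Z)$ and is norm continuous in $s$. Moreover, $\|[P^s,\phi]\|\to0$ as $s\to\infty$.
\end{prop}

\begin{pf}
Let $\rho$ be the left regular representation of $G$, and let $\eps>0$. We first find a smooth unit vector $\eta\in C_c(G)$ with $\|d\rho(V)\eta\|\leqslant\eps|V|$ for all $V\in\mathfrak g$. Fix a probability density $\theta\in C_c^\infty(G)$. By amenability, there is a unit vector $\eta_0\in C_c(G)$ which is as nearly invariant as we please under the support of $\theta$. We have $d\rho(V)\rho(\theta)=\rho(\theta_V)$, where $\theta_V$ is a derivative of $\theta$ and has integral zero. So we may take $\eta$ to be $\rho(\theta)\eta_0$, normalised.

Put $\omega(g)=(\rho(g)\eta|\eta)$, which has compact support, and $\xi(z)=\rho(g_{y,z})\eta$. By \eqref{eq:lip} and Lemma~\ref{lem:comm}, and since $\xi^*\xi=1$,
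\[
\|\xi^*(P^s_{\Omega_y}\otimes1)\xi-P^s_{\Omega_y}\|\leqslant C\eps\quad\text{for all }y\text{ and }s\ .
\]
The first operator has the kernel $K^s_{\Omega_y}(z,w)\,\omega(g_{y,z}^{-1}g_{y,w})$. An affine change of variables alters $\psi_\Omega$ only by a constant, so
\[
K^s_{g^{-1}\Omega}(z,w)=(\det L_g)^2K^s_\Omega(g(z),g(w))\ .
\]
Hence, this kernel is of the form \eqref{eq:regular}, with
\[
k^s(y,g)=\det L_g\cdot K^s_{\Omega_y}(0,g(0))\,\omega(g)\ .
\]
By Proposition~\ref{prop:cont}, $k^s(y,g)$ is continuous in $(s,y,g)$. If $\phi$ has compact support, the functions $\phi k^s$ are supported in a fixed compact subset of $\cG(Z)$. They thus form a norm continuous path in $A(Z)$, at distance at most $C\eps\|\phi\|$ from $\phi P^s$. This proves the first assertion.

For the second, extend $\phi\in C_c(N(Z))$ to $\Phi_0\in C_c(Z)$, and put $\Phi(y)=\int_G\theta(h)\Phi_0(yh)\,dh$. As $\theta$ concentrates at the identity, $\Phi\to\Phi_0$ uniformly. The left invariant derivatives of $g\mapsto\Phi(yg)$ are bounded uniformly in $y$. By \eqref{eq:lip} and Lemma~\ref{lem:comm}, the commutator of $P^s$ with $\Phi|N(Z)$ is $O(s^{-1/2})$. The assertion follows by density.
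\end{pf}

\subsection{Definition and Naturality}

Writing $\phi$ as a product of two functions, we see that $P^s\phi P^s\in A(Z)$. By Proposition~\ref{prop:member}, this expression is asymptotically multiplicative in $\phi$. Hence, the pairs $(\phi,a)$, where $\phi\in C_0(N(Z))$ and $a:[0,\infty[\,\to A(Z)$ is continuous with $\|a(s)-P^s\phi P^s\|\to0$, form a C$^*$-algebra $\cE(Z)$. It fits into an extension
\[
0\longrightarrow C_0([0,\infty[\,,A(Z))\longrightarrow\cE(Z)\xrightarrow{\ e_\infty\ }C_0(N(Z))\longrightarrow0
\]
with contractible ideal. Let $e_0(\phi,a)=a(0)$.

\begin{defn}
The \emph{quantisation map} of the family $Z$ is
\[
q_Z=e_{0*}\circ e_{\infty*}^{-1}:K^*(N(Z))\longrightarrow K_*(A(Z))\ .
\]
\end{defn}

Evaluations at different $s$ are homotopic. So if $N(Z)$ is compact and $u$ is an invertible matrix function on it, then
\begin{equation}\label{eq:qu}
q_Z[u]=[P^suP^s+1-P^s]\quad\text{for large }s\ .
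\end{equation}

\begin{lem}\label{lem:natural}
For an open invariant subset $U\subset Z$, the maps $q_U$, $q_Z$ and $q_{Z\setminus U}$ form a morphism of six term exact sequences.
\end{lem}

\begin{pf}
The sequence $0\to\cE(U)\to\cE(Z)\to\cE(Z\setminus U)\to0$ is exact by the nine lemma, and $e_0$ and $e_\infty$ are morphisms of extensions.
\end{pf}

\section{Topological Expression of the Groupoid $K$-Theory}

\subsection{Free Actions}

Let $W$ be a second countable, locally compact Hausdorff space, and let $x:W\to\cX$ be continuous. Let $G$ act on the second factor of $W\times G$. The map $(w,h)\mapsto x(w)h$ makes this space a family, which we call \emph{free}. Its normal points are the $(w,g_{x(w),z})$, so they form the open set
\[
E=\{(w,z)\mid z\in\Omega_{x(w)}\}\subset W\times\CC^n\ .
\]
The groupoid is $E\times_WE$. Its C$^*$-algebra consists of the compact operators on the full Hilbert $C_0(W)$-module obtained by completing $C_c(E)$ in the fibrewise $L^2$ norm. Quantisation is thus a map $K^*(E)\to K^*(W)$. If $W$ is a point, this map depends only on the domain, and we denote it by $q_\Omega:K^0(\Omega)\to\ZZ$.

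\begin{prop}\label{prop:free}
The quantisation map of a free family is an isomorphism. Moreover, let $\Omega'\Subset\Omega$ be convex with smooth boundary, and let $u$ be a smooth invertible matrix function on $\partial\Omega'$. Consider $\delta[u]\in K^0(\Omega')$ as an element of $K^0(\Omega)$. Then $q_\Omega\delta[u]=w_{\partial\Omega'}(u)$.
\end{prop}

\begin{pf}
Call a compact subset of $W$ \emph{small} if the corresponding domains all contain a common closed ball $\overline B$. Every point has a small neighbourhood.

Suppose first that $W$ itself is small. Polar coordinates identify $E\setminus(W\times B)$ with $W\times S^{2n-1}\times[0,1[\,$, whose $K$-theory vanishes. So $K^*(E)$ is a free $K^*(W)$-module on the Bott class $\mathfrak b$, which we normalise by the inclusion in $\CC^n$. Both $e_0$ and $e_\infty$ are $C(W)$-linear. Hence, $q$ is $K^*(W)$-linear, and is determined by $q(\mathfrak b)\in K^0(W)$. The rank of this class at $w$ is $q_{\Omega_{x(w)}}(\mathfrak b)$.

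It follows that the integer $q_\Omega(\mathfrak b)$ is constant along continuous paths of proper convex domains. Every such domain is joined to $\BB$, by intersecting it with a shrinking ball and then dilating. So it suffices to compute $q_\BB$.

Apply Proposition~\ref{prop:hat} to $x_0=(\BB,\id)$. Let $u$ be invertible on $\partial\BB$, extend it to $\overline\BB$, and pull it back by $\pi$. By Lemma~\ref{lem:natural} and \eqref{eq:qu}, $q_\BB\delta[u]=\ind T^s_u$ for large $s$. At boundary points $x$, the map $\beta_x$ takes values in the sphere and is therefore constant. Thus, $u$ commutes with $P^s$ modulo $\KK$, and $T^s_u$ is Fredholm for all $s\geqslant0$. By norm continuity, its index is that of $T_u^0$, namely $w_{\partial\BB}(u)$ \cite{Ve,BdM}.

Both $\delta:K^1(\partial\BB)\to K^0(\BB)$ and $w_{\partial\BB}:K^1(\partial\BB)\to\ZZ$ are isomorphisms, so $q_\Omega(\mathfrak b)=\pm1$ for all $\Omega$. A radial homeomorphism $\overline{\Omega'}\to\overline\BB$ preserves the Bott class and the integral \eqref{eq:bdm}. This gives the second assertion.

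Classes of rank zero on a compact space are nilpotent. So $q(\mathfrak b)$ is a unit, and $q$ is bijective for small $W$. In general, Lemma~\ref{lem:natural} and the five lemma show that $q$ is bijective over every locally closed subset of a small set, since such a subset is a difference of two small sets. A relatively compact open subset of $W$ has a finite filtration by open sets whose layers are of this kind. Finally, $W$ is an increasing union of relatively compact open subsets, and $K$-theory commutes with inductive limits.
\end{pf}

\subsection{Reduction by Wiener--Hopf Extensions}

\begin{thm}\label{thm:iso}
For every family $Z$, the map $q_Z$ is an isomorphism.
\end{thm}

\begin{pf}
Choose closed connected subgroups $1=H_0\subset H_1\subset\dots\subset H_m=G$, where $H_j$ is normal in $H_{j+1}$ with quotient $\RR$. Let $Z_j=Z\times(H_j\backslash G)$, with the diagonal action, mapped to $\cX$ through the first factor. Then $Z_m=Z$. The change of variables $(y,h)\mapsto(yh^{-1},h)$ shows that $Z_0$ is a free family. By Proposition~\ref{prop:free}, it suffices to show that $q_{Z_{j+1}}$ is bijective if $q_{Z_j}$ is.

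The map $H_j\backslash G\to H_{j+1}\backslash G$ is a $G$-equivariant principal $\RR$-bundle. Let $M_j$ be the associated bundle with fibre $]-\infty,\infty]$. This $G$-space contains $H_j\backslash G$ as an open subset with complement $H_{j+1}\backslash G$. So we have an extension
\begin{equation}\label{eq:wh}
0\longrightarrow A(Z_j)\longrightarrow A(Z\times M_j)\longrightarrow A(Z_{j+1})\longrightarrow0\ .
\end{equation}
Principal $\RR$-bundles are trivial. Hence, as a space, $M_j$ is a product with a closed half-line. It follows that both $N(Z\times M_j)=N(Z)\times M_j$ and $Z\times M_j$ have vanishing $K$-theory. By Proposition~\ref{prop:morita} and Connes's Thom isomorphism, so has $A(Z\times M_j)$.

Therefore, the connecting maps of \eqref{eq:wh} and of its commutative counterpart are all isomorphisms. By Lemma~\ref{lem:natural}, they intertwine $q_{Z_{j+1}}$ and $q_{Z_j}$.
\end{pf}

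\begin{rem}\label{rem:inverse}
The proof describes $q_Z^{-1}$. Each extension \eqref{eq:wh} is a one-variable Wiener--Hopf extension with coefficients, in the sense of \cite{Ri}. Their $m=n^2+2n$ index maps carry $K_*(A(Z))$ to the topological $K$-theory of $Z$. From there, one returns to $K^*(N(Z))$ by the inverses of the map in Proposition~\ref{prop:free} and of topological coboundary maps.
\end{rem}

\section{Orbits of Definable Domains}

\subsection{Limits along Paths}

\begin{lem}\label{lem:path}
Let $x\in\cX$, and let $\gamma:[0,\infty[\,\to G$ be continuous. If $x\gamma(t)\to y\in\cX$ as $t\to\infty$ and $y\notin xG$, then $\dim G_y>\dim G_x$.
\end{lem}

\begin{pf}
Put $x_t=x\gamma(t)$. Choose $t_k\to\infty$ such that the Lie algebras $\mathfrak h_k$ of the stabilisers $S_k$ of $x_{t_k}$ converge in the Grassmannian to some $\mathfrak h$. Then $\dim\mathfrak h=\dim G_x$ and $\mathfrak h\subset\mathfrak g_y$. Let $V$ be a complement of $\mathfrak h$ in $\mathfrak g$.

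Transversality is an open condition. So there is $\eps>0$ such that for all large $k$, the map $v\mapsto S_k\exp v$ is a local diffeomorphism from $\{v\in V\mid|v|<2\eps\}$ to $S_k\backslash G$. Since $G_y$ is a closed subgroup, we may also assume that $\exp v\in G_y$ and $|v|\leqslant\eps$ imply $v\in\mathfrak g_y$. The image $O_k$ of $\{|v|<\eps\}$ is open and relatively compact, and its boundary lies in the image of $\{|v|=\eps\}$.

The path $t\mapsto S_k\gamma(t_k)^{-1}\gamma(t)$, $t\geqslant t_k$, starts in $O_k$. It must leave $O_k$, for otherwise $x_t$ would remain in a compact subset of $xG$. Hence, there are $t_k'\geqslant t_k$ and $v_k\in V$ with $|v_k|=\eps$ and $x_{t_k}\exp v_k=x_{t_k'}$. A cluster point $v$ of $(v_k)$ satisfies $y\exp v=y$. So $v$ is a non-zero element of $\mathfrak g_y\cap V$.
\end{pf}

\subsection{The Orbit Closure}

Fix an o-minimal expansion of the real field; the semialgebraic sets are the basic example. We use the following facts \cite{vdD}. A definable set has finitely many connected components. A definable family of non-empty sets has a definable choice function. A definable map on $]0,1[$ is continuous near $0$.

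We also use the definability of Hausdorff limits \cite{MS,LS}: if a sequence of non-empty compact fibres of a bounded definable set converges in the Hausdorff metric, then its limit is definable.

\begin{prop}\label{prop:tame}
Assume that the graph of $\beta_0$ is definable, and let $x\in X$. Then $G_x$ is connected, and $\dim G_x\leqslant2n$. If $y\in\overline{xG}\setminus xG$, then $\dim G_y>\dim G_x$.
\end{prop}

\begin{pf}
The functions $(1+|z|)^{-1}F_{x_0g}(z)$ extend by zero to the sphere $\CC^n\cup\{\infty\}$. Their graphs form a bounded definable family of compact sets, and convergence in the metric $d$ implies Hausdorff convergence of the graphs. So $F_x$ is definable for every $x\in X$, and then so are $\Omega_x$ and $\beta_x$. Consequently, for $x,y\in X$, the function $g\mapsto d(xg,y)$ is definable.

Let $y\in\overline{xG}\setminus xG$. Choose $g(\eps)$ definably with $d(xg(\eps),y)<\eps$. This is a continuous path for small $\eps$, and Lemma~\ref{lem:path} applies.

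The group $G_x=\{g\mid d(xg,x)=0\}$ is definable, so it has finitely many components. Its identity component is simply connected and completely solvable, and hence equals $\exp\mathfrak g_x$. If $\exp V\in G_x$, then $\exp(lV)\in\exp\mathfrak g_x$ for some $l\geqslant1$. Since $\exp$ is injective, $V\in\mathfrak g_x$. So $G_x$ is connected. By \eqref{eq:equiv}, it acts freely on $\Omega_x$, which bounds its dimension.
\end{pf}

\section{Proof of the Toeplitz Index Formula}

\subsection{Proof of the Main Theorem}

We prove Theorem~\ref{thm:index}. The unitary $h\mapsto\det\beta_0'\cdot h\circ\beta_0$ identifies $L^2(D)$ with $L^2(\Omega_0)$ and intertwines the Bergman projections. Since $\hD$ is compact, Proposition~\ref{prop:member} gives $P^s\in\cA$. By Proposition~\ref{prop:hat}, $\cA$ acts faithfully and contains $\KK$. It contains $T_f=P^0(f\circ\pi)P^0$ for $f\in C(\overline D)$, and
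\begin{equation}\label{eq:limit}
\lambda_x(T_f)=P^0_{\Omega_x}\,(f\circ\beta_x)\,P^0_{\Omega_x}\quad\text{for all }x\in X\ .
\end{equation}
The rest of (i) is Theorem~\ref{thm:iso} and Lemma~\ref{lem:natural}, applied to the families $YG\subset X$.

For (ii), note that $\cA/\KK=C^*(\cG|\partial\hD)$. If $a$ is Fredholm, then $a+1-P$ is invertible modulo $\KK$, and defines a class $[a]\in K_1(\cA/\KK)$. Two Fredholm matrices have the same class exactly if they are stably homotopic. By (i), there is a unique $[u]\in K^1(\partial\hD)$ with $q_{\partial\hD}[u]=[a]$. By \eqref{eq:qu}, this equation says that $a$ is stably homotopic to $T^s_u$ for large $s$. Applying the index map, we find
\[
\ind a=q_{\Omega_0}\delta[u]\ ,\quad\text{where }\delta[u]\in K^0(D)=K^0(\Omega_0)\ .
\]
Let $\Omega'\Subset\Omega_0$ be a smoothly bounded convex domain which contains $\beta_0^{-1}(\overline{D'})$. By naturality of the coboundary, $\delta[u]$ is the image of $\delta[u|\partial\Omega']\in K^0(\Omega')$. So Proposition~\ref{prop:free} gives $\ind a=w_{\partial\Omega'}(u)$. The integrand in \eqref{eq:bdm} is closed wherever $u$ is invertible. By Stokes's theorem, $w_{\partial\Omega'}(u)=w_S(u)$.\qed

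\subsection{The Composition Series}

We prove Theorem~\ref{thm:type}. A limit of stabiliser algebras $\mathfrak g_{x_k}$, where $x_k\to x$, lies in $\mathfrak g_x$. So the invariant sets $U_j=\{x\in X\mid\dim G_x<j\}$ are open. Put $I_j=A(U_j)$. By Proposition~\ref{prop:tame}, we have $U_{2n+1}=X$ and $U_1=x_0G$, and every orbit in $U_{j+1}\setminus U_j$ is closed in this set. In particular, all orbits in $X$ are locally closed.

By Glimm's theorem \cite{Gl}, see also \cite{Wi}, each irreducible representation of $C_0(U_{j+1}\setminus U_j)\rtimes G$ therefore factors through $C_0(xG)\rtimes G$ for a unique orbit $xG$. By the imprimitivity theorem, the latter algebra is Morita equivalent to $C^*(G_x)$. Together with Proposition~\ref{prop:morita}, this describes the spectrum of $I_{j+1}/I_j$.

The groups $G_x$ are connected closed subgroups of $G$, so they are simply connected and completely solvable. Such groups are of type~I \cite{Ta}. Hence, the image of every irreducible representation of $\cA$ contains the compact operators, and $\cA$ is of type~I. The subalgebra $\cT(D)$ is then of type~I, and each of its irreducible representations is contained in the restriction of one of $\cA$ \cite[4.3.5, 2.10.2]{Di}. The assertion on the index maps is Theorem~\ref{thm:index}~(i).\qed

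\subsection{A Smooth Convex Domain which is not of Type I}

We prove Theorem~\ref{thm:wild} in three steps. We construct a model domain, find the rotation algebra among its Toeplitz operators, and realise the model as a limit of rescalings.

\emph{Step 1.} Let $\Delta$ be the unit disc. For $c\in\RR^5$ and $m=0,\dots,4$, put
\[
\mu_m(c)=\int_\Delta|w|^{2m}\exp\Bigl(-|w|^2-\sum\nolimits_{j=0}^4c_j|w|^{2j}\Bigr)\ .
\]
The Jacobian of $\mu$ is the negative of a Gram matrix, so $\mu$ is a local diffeomorphism. Let $\phi_0=0$, and let $\phi_1,\dots,\phi_4$ be the real and imaginary parts of $e^{2i\re\zeta}$ and $e^{2i\im\zeta}$, $\zeta\in\CC$. For small $\eps>0$, there is a smooth map $c:\CC\to\RR^5$, of $C^2$ norm $O(\eps)$, with
\[
\mu(c(\zeta))=\mu(0)+\eps\phi(\zeta)\ .
\]
Let $\kappa\in C_c^\infty(\CC)$ equal one on $\Delta$. If $\eps$ is small enough, then
\[
Q(w,\zeta)=|w|^2+|\zeta|^2+\kappa(w)\sum\nolimits_{j=0}^4c_j(\zeta)|w|^{2j}
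\]
is convex on $\CC^2$, and $Q\geqslant|\zeta|^2-1$. Our model is the proper convex domain
\[
\Omega=\{(w,\zeta,v)\in\CC^3\mid|w|<1\ ,\ \re v>Q(w,\zeta)\}\ .
\]

\emph{Step 2.} Let $B$ be the C$^*$-algebra generated by the Toeplitz operators on $A^2(\Omega)$ with symbols $|w|^{2m}$, $m=0,\dots,4$. The Paley--Wiener theorem in the variable $v$ gives
\[
A^2(\Omega)\cong\int_{]0,\infty[}^\oplus A^2(\Delta\times\CC,e^{-\tau Q})\,d\tau\ ,
\]
and $B$ acts fibrewise. It commutes with rotations of $w$, so it preserves the functions independent of $w$. In the fibre over $\tau$, these form the space
\[
\mathcal F_\tau=A^2(\CC,\sigma_{0,\tau})\ ,\quad\text{where}\quad\sigma_{m,\tau}(\zeta)=\int_\Delta|w|^{2m}e^{-\tau Q(w,\zeta)}\ .
\]
The $m$-th generator acts on $\mathcal F_\tau$ as the Toeplitz operator with symbol $\sigma_{m,\tau}/\sigma_{0,\tau}$.

The weight $\sigma_{0,\tau}$ is continuous in $\tau$, and comparable to $e^{-\tau|\zeta|^2}$, locally uniformly in $\tau$. Embed $\mathcal F_\tau$ in $L^2(\CC)$ by multiplication with $\sigma_{0,\tau}^{1/2}$. The polynomials are dense in each $\mathcal F_\tau$, and their images vary continuously. Weak limits of elements of $\mathcal F_{\tau_k}$, where $\tau_k\to\tau$, lie in $\mathcal F_\tau$. As in the proof of Proposition~\ref{prop:cont}, the projections onto $\mathcal F_\tau$ are therefore strongly continuous, and so are the generators. Hence, the norm at $\tau=1$ of a polynomial in the generators is at most its essential supremum. Thus, $B$ is represented on $\mathcal F_1$.

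By construction, $\sigma_{m,1}=e^{-|\zeta|^2}(\mu_m(0)+\eps\phi_m)$. So $\mathcal F_1$ is the Fock space, and the image of $B$ is generated by the Toeplitz operators with symbols $e^{a\zeta-\bar a\bar\zeta}$, $a=1,i$. These are the multiples $e^{-1/2}W_a$ of the Weyl unitaries $W_a=\exp(a\zeta-\bar a\,\partial_\zeta)$. Since $W_iW_1=e^{2i}W_1W_i$, the image is the irrational rotation algebra with parameter $1/\pi$.

\emph{Step 3.} Let $\chi$ be smooth and convex on $\RR$, with $\chi(t)=0$ for $t\leqslant0$ and $\chi(t)=t-1$ for $t\geqslant2$. Then $\chi$ is increasing, and $\chi(t)\geqslant t-1$. Let $\vartheta\geqslant0$ be a smooth convex function on $\CC$ of superlinear growth which vanishes exactly on $\overline\Delta$. Put $a_k=2^{-k}$, and consider the smooth convex functions
\[
f_k(z_1,z_2)=\chi\Bigl(Q\bigl(z_1,a_k^{-2}(z_2-a_k)\bigr)+\Lambda_k\bigl(\re z_2-\tfrac34a_k\bigr)\Bigr)\ .
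\]
Take $\Lambda_k$ so large that, for $|z_1|,|z_2|\leqslant1$, the argument of $\chi$ is at most $0$ where $\re z_2\leqslant\frac58a_k$, and at least $2$ where $\re z_2\geqslant\frac78a_k$. Then choose $\delta_k$ decreasing to zero so quickly that $\delta_k\Lambda_k\to0$, and that the $C^k$ norm of $\delta_kf_k$ on $\{|z_1|,|z_2|\leqslant k\}$ is at most $2^{-k}\delta_{k-1}$. The function
\[
r(z)=\vartheta(z_1)+\vartheta(z_2)+\vartheta(z_3)+\sum\nolimits_{k\geqslant1}\delta_kf_k(z_1,z_2)-\re z_3
\]
is smooth and convex, tends to $+\infty$ at infinity, and is negative at $(0,0,\frac12)$. So $D=\{r<0\}$ is a bounded convex domain with smooth boundary.

Define $g_k\in G$ by $g_k(w,\zeta,v)=z$, where
\[
z_1=w\ ,\quad z_2=a_k+a_k^2\zeta\ ,\quad z_3=\delta_k\bigl(v+\Lambda_k(z_2-\tfrac34a_k)-1\bigr)\ .
\]
From $\chi(t)\geqslant t-1$, we obtain
\begin{equation}\label{eq:lower}
\delta_k^{-1}\,r\circ g_k\geqslant\delta_k^{-1}\vartheta(w)+Q(w,\zeta)-\re v\quad\text{on }\CC^3\ .
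\end{equation}
Consider a compact subset of $\{|w|\leqslant1\}$. For large $k$, we have $|z_2-a_k|\leqslant a_k/8$ and $|z_3|\leqslant1$ on it. So the $\vartheta$ terms vanish, as do the $f_j$ with $j<k$, and the argument of $\chi$ in $f_k$ is at least $2$. The terms with $j>k$ contribute at most $2^{-k}\delta_k$. Hence, $\delta_k^{-1}\,r\circ g_k\to Q-\re v$ uniformly on this compact set.

Together with \eqref{eq:lower}, this shows that $g_k^{-1}D\to\Omega$. Moreover, $g_k\to(w,0,0)$ locally uniformly. So for $x_0=(D,\id)$, the family $X$ contains the point $x$ with $\Omega_x=\Omega$ and $\beta_x=(w,0,0)$. By \eqref{eq:limit}, $\lambda_x$ maps the subalgebra of $\cT(D)$ generated by $T_{|z_1|^{2m}}$, $m=0,\dots,4$, onto $B$. By Step 2, this subalgebra has an irrational rotation algebra as a quotient. The latter is simple, unital and infinite dimensional, so it is not of type~I. Since type~I passes to subalgebras and quotients, $\cT(D)$ is not of type~I.\qed

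\begin{thebibliography}{99}

\bibitem{Al} A.~Alldridge, Convex polytopes and the index of Wiener--Hopf operators, J. Operator Theory 65 (2011) 145--155.

\bibitem{AJ1} A.~Alldridge, T.R.~Johansen, Spectrum and analytical indices of the C$^*$-algebra of Wiener--Hopf operators, J. Funct. Anal. 249 (2007) 425--453.

\bibitem{AJ2} A.~Alldridge, T.R.~Johansen, An index theorem for Wiener--Hopf operators, Adv. Math. 218 (2008) 163--201.

\bibitem{ADR} C.~Anantharaman-Delaroche, J.~Renault, Amenable Groupoids, Monogr. Enseign. Math. 36, Geneva, 2000.

\bibitem{Bl} Z.~B\l{}ocki, A note on the H\"ormander, Donnelly--Fefferman, and Berndtsson $L^2$-estimates for the $\dbar$-operator, Ann. Polon. Math. 84 (2004) 87--91.

\bibitem{BdM} L.~Boutet de Monvel, On the index of Toeplitz operators of several complex variables, Invent. Math. 50 (1979) 249--272.

\bibitem{Co} A.~Connes, An analogue of the Thom isomorphism for crossed products of a C$^*$-algebra by an action of $\RR$, Adv. Math. 39 (1981) 31--55.

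\bibitem{CM} R.E.~Curto, P.S.~Muhly, C$^*$-algebras of multiplication operators on Bergman spaces, J. Funct. Anal. 64 (1985) 315--329.

\bibitem{Di} J.~Dixmier, C$^*$-Algebras, North-Holland, Amsterdam, 1977.

\bibitem{DF} H.~Donnelly, C.~Fefferman, $L^2$-cohomology and index theorem for the Bergman metric, Ann. of Math. 118 (1983) 593--618.

\bibitem{vdD} L.~van den Dries, Tame Topology and O-minimal Structures, Cambridge University Press, 1998.

\bibitem{Fr} S.~Frankel, Applications of affine geometry to geometric function theory in several complex variables I, Proc. Sympos. Pure Math. 52, Part 2 (1991) 183--208.

\bibitem{FS} S.~Fu, E.J.~Straube, Compactness of the $\dbar$-Neumann problem on convex domains, J. Funct. Anal. 159 (1998) 629--641.

\bibitem{Gl} J.~Glimm, Locally compact transformation groups, Trans. Amer. Math. Soc. 101 (1961) 124--138.

\bibitem{Gu} E.~Guentner, Berezin quantization and $K$-homology, Comm. Math. Phys. 240 (2003) 423--446.

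\bibitem{Ha} R.~Hagger, The essential spectrum of Toeplitz operators on the unit ball, arXiv:1705.04553.

\bibitem{Ho} L.~H\"ormander, $L^2$ estimates and existence theorems for the $\dbar$ operator, Acta Math. 113 (1965) 89--152.

\bibitem{LS} J.-M.~Lion, P.~Speissegger, A geometric proof of the definability of Hausdorff limits, Selecta Math. 10 (2004) 377--390.

\bibitem{MS} D.~Marker, C.~Steinhorn, Definable types in o-minimal theories, J. Symbolic Logic 59 (1994) 185--198.

\bibitem{MR} P.S.~Muhly, J.N.~Renault, C$^*$-algebras of multivariable Wiener--Hopf operators, Trans. Amer. Math. Soc. 274 (1982) 1--44.

\bibitem{MRW} P.S.~Muhly, J.N.~Renault, D.P.~Williams, Equivalence and isomorphism for groupoid C$^*$-algebras, J. Operator Theory 17 (1987) 3--22.

\bibitem{NP} N.~Nikolov, P.~Pflug, Estimates for the Bergman kernel and metric of convex domains in $\CC^n$, Ann. Polon. Math. 81 (2003) 73--78.

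\bibitem{No} T.~Nomura, Family of Cayley transforms of a homogeneous Siegel domain parametrized by admissible linear forms, Differential Geom. Appl. 18 (2003) 55--78.

\bibitem{PS} Y.~Peterzil, C.~Steinhorn, Definable compactness and definable subgroups of o-minimal groups, J. London Math. Soc. 59 (1999) 769--786.

\bibitem{Re} J.~Renault, A Groupoid Approach to C$^*$-Algebras, Lecture Notes in Math. 793, Springer, 1980.

\bibitem{Ri} M.A.~Rieffel, Connes' analogue for crossed products of the Thom isomorphism, Contemp. Math. 10 (1982) 143--154.

\bibitem{SSU} N.~Salinas, A.~Sheu, H.~Upmeier, Toeplitz operators on pseudoconvex domains and foliation C$^*$-algebras, Ann. of Math. 130 (1989) 531--565.

\bibitem{SZ} J.~\v{S}pakula, J.~Zhang, Quasi-locality and property A, J. Funct. Anal. 278 (2020) 108299.

\bibitem{Ta} O.~Takenouchi, Sur la facteur-repr\'esentation d'un groupe de Lie r\'esoluble de type (E), Math. J. Okayama Univ. 7 (1957) 151--161.

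\bibitem{Tu} J.-L.~Tu, La conjecture de Baum--Connes pour les feuilletages moyennables, $K$-Theory 17 (1999) 215--264.

\bibitem{U1} H.~Upmeier, Toeplitz C$^*$-algebras on bounded symmetric domains, Ann. of Math. 119 (1984) 549--576.

\bibitem{U2} H.~Upmeier, Fredholm indices for Toeplitz operators on bounded symmetric domains, Amer. J. Math. 110 (1988) 811--832.

\bibitem{U3} H.~Upmeier, Toeplitz Operators and Index Theory in Several Complex Variables, Birkh\"auser, Basel, 1996.

\bibitem{Ve} U.~Venugopalkrishna, Fredholm operators associated with strongly pseudoconvex domains in $\CC^n$, J. Funct. Anal. 9 (1972) 349--373.

\bibitem{VGP} E.B.~Vinberg, S.G.~Gindikin, I.I.~Piatetski-Shapiro, Classification and canonical realization of complex homogeneous bounded domains, Trudy Moskov. Mat. Obshch. 12 (1963) 359--388.

\bibitem{Wi} D.P.~Williams, Crossed Products of C$^*$-Algebras, American Mathematical Society, Providence, 2007.

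\bibitem{Zi} A.~Zimmer, Compactness of the $\dbar$-Neumann problem on domains with bounded intrinsic geometry, J. Funct. Anal. 281 (2021) 108992.

\end{thebibliography}

\end{document}
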